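\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\aco}{\operatorname{aco}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newtheorem{Trm}{Theorem}
\newtheorem{trma}{Theorem}
\renewcommand{\thetrma}{\Alph{trma}}
\newtheorem{Def}{Definition}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\newtheorem{Sup}{Assumption}

\title{Entropy numbers of operators from a Hilbert space and small
deviations in the uniform norm: an inverse theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
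\maketitle

\section{Introduction}

In this paper we characterize the order of entropy numbers, including the
power of the logarithm, for operators from a Hilbert space into a space of
bounded functions. The class of operators includes all H\"older continuous
operators over a finite-dimensional compact set whose entropy numbers decay
as a power faster than $n^{-1/2}$. We show that the usual way of proving
upper estimates, by a finite rank approximation followed by a reduction to
a diagonal operator, can always be made to give the correct power of the
logarithm. The same holds for small deviations of Gaussian fields and for
volumes of polytopes.

\begin{Def}
For a subset $K$ of a normed space, let ${\cal N}(K,\eta)$ be the least
number of balls of radius $\eta$ that cover $K$. The entropy numbers of an
operator $S:X\to Y$ are
$e_n(S)=\inf\{\eta:\ {\cal N}(S(B_X),\eta)\le 2^{n-1}\}$, where $B_X$ is
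the unit ball of $X$.
\end{Def}

Vasil'eva \cite{vas} found the orders of entropy numbers for embeddings of
weighted Sobolev spaces on a John domain into weighted $L_q$, $q<\infty$.
Her upper estimates, like most others in this area, come from subtracting
operators of finite rank and applying the theorem of Sch\"utt
\cite{schutt}. One of the applications named in \cite{vas} is to small
deviations of Gaussian random functions. Kuelbs and Li \cite{kl} and Li and
Linde \cite{ll} showed that this problem is equivalent to estimating
entropy numbers of an operator on a Hilbert space.

In the uniform norm, the role of Sch\"utt's theorem is played by the
inequality of \v Sid\'ak \cite{sidak} and by the related estimates of
Gluskin \cite{gluskin}, Carl and Pajor \cite{cp}, and Ball and Pajor
\cite{bp}. For their use in small deviations see \cite{al,dkll}. Whether the
resulting logarithmic factor is exact has had to be decided for each
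operator separately. For the Brownian sheet this was done by Talagrand
\cite{tal94} in dimension two, and only recently by Bilyk, Neumayer and
Ullrich \cite{bnu} in all dimensions.

Li and Linde \cite{ll}, using results of Pisier \cite{pisier}, compared
small deviations with Gaussian mean widths of finite rank remainders, with
a loss of $\ln n$. Paouris and Pathak \cite{pp} and, independently, Bizeul
(see the account in \cite{pp}) compared volume with mean width, with a loss
of $\sqrt{\ln n}$. The example of the cube shows that mean widths cannot do
better. Mourtada \cite{mour} expressed the Gaussian measure of a symmetric
convex set through covering numbers and local widths of its polar body.
Our question is the inverse one: what must a set look like if these
quantities are small for its convex hull?

The rest of this section contains notation and the main results. Known
facts are collected in \S2. In \S3 we estimate how well a sum of
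independent vectors can be predicted from a given amount of information;
this is the main step. Theorem~\ref{th1} is proved in \S4, and
Theorems~\ref{th2}--\ref{th4} in \S5.

We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if
$f\lesssim g\lesssim f$. Parameters on which $C$ depends are placed under
the sign or named in the text.

Let $H$ be a real separable Hilbert space with norm $|\cdot|$. By $\aco T$
we denote the closed absolutely convex hull of $T\subset H$, and by $P_F$
the orthogonal projection onto $F$. A bounded set $T$ defines the operator
$$
S_T:H\to l_\infty(T),\qquad (S_Th)(t)=\la h,t\ra .
$$
Every bounded operator from $H$ into a space of bounded functions has this
form. Let $\la G,t\ra$ be the standard Gaussian process on $H$. We set
$$
\|G\|_T=\sup_{t\in T}|\la G,t\ra|,\qquad
\varphi_T(r)=-\ln\Prob(\|G\|_T\le r),\qquad
r_n(T)=\inf\{r:\ \varphi_T(r)\le n\}.
$$

\begin{Def}
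A sequence $(u_j)_{j\ge1}\subset H$ is called $n$-short if
$|u_j|\le \ln^{-1/2}(e+j/n)$ for all $j$. We denote by $\sigma_n(T)$ the
infimum of all $\lambda>0$ such that
\begin{equation}\label{incl}
T\subset F+\lambda\aco\{u_j\}
\end{equation}
for some subspace $F$ with $\dim F<n$ and some $n$-short sequence $(u_j)$.
\end{Def}

The numbers $\sigma_n(T)$ do not increase with $n$. The union of an
$n_1$-short and an $n_2$-short sequence, ordered by decreasing norm, is
$(n_1+n_2)$-short. The majorizing measure theorem of Talagrand says that
$\sigma_1(T)\asymp \E\|G\|_T\asymp r_1(T)$. Our main result is its analogue
for probabilities of size $e^{-n}$.

\begin{Trm}\label{th1}
1. Let $\eps>0$, $N\ge3$ and $\card T\le N$. Then for all $n\in\N$
\begin{equation}\label{main}
\sigma_{14n}(T)\underset{\eps}{\lesssim}(\ln N)^{\eps}\,r_n(T).
\end{equation}
2. There is an absolute constant $C$ such that for any $T$ and any integer
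$l\ge0$
\begin{equation}\label{direct}
r_{C2^l}(T)\le C\sum_{i=0}^{l}\exp\bigl(-2^{(l-i)/2}\bigr)\,\sigma_{2^i}(T).
\end{equation}
\end{Trm}

Assertion 2 is the standard method, and assertion 1 is its converse. The
vectors $u_j$ need not belong to $\aco T$. For example, if $T$ consists of
the averages of $d$ distinct vectors of an orthonormal basis of $\R^n$, the
proof has to recover something like the basis itself.

Now let $T$ be infinite, and suppose that for some $C>0$
\begin{equation}\label{cover}
\ln{\cal N}(T,\eta)\le C\ln^C(2+1/\eta),\qquad \eta>0 .
\end{equation}
This holds whenever $T$ is a H\"older image of a bounded subset of $\R^d$.
So it covers every H\"older continuous Gaussian field on such a set. It
also covers every embedding of a Hilbert function space into a weighted
$L_\infty$ for which the weighted point evaluations are H\"older
continuous.

\begin{Trm}\label{th2}
Let \eqref{cover} hold, and let $a>0$, $b\in\R$. The following are
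equivalent:
\begin{enumerate}
\item $\sigma_n(T)=n^{-a}(\ln n)^{b+o(1)}$ as $n\to\infty$;
\item $e_n(S_T)=n^{-a-1/2}(\ln n)^{b+o(1)}$ as $n\to\infty$;
\item $\varphi_T(r)=r^{-1/a}(\ln (1/r))^{b/a+o(1)}$ as $r\to0$.
\end{enumerate}
They remain equivalent if each equality is replaced by $\le$.
\end{Trm}

If $(u_j)\subset\R^n$ is $n$-short, then the set
$U=\{y:\ \sup_j|\la y,u_j\ra|\le1\}$ satisfies $(\vol U)^{1/n}\gtrsim1$.
This is the estimate of Gluskin and Ball--Pajor type; see \eqref{sid}
below. It turns out to account for the volume of every symmetric polytope.

\begin{Trm}\label{th3}
Let $K\subset\R^n$ be a symmetric polytope with at most $2N$ facets,
$N\ge3$, and let $\eps>0$. Then there are a set $U$ as above and a linear
map $A$ such that
$$
A(U)\subset K,\qquad
|\det A|^{1/n}\underset{\eps}{\gtrsim}(\ln N)^{-\eps}(\vol K)^{1/n}.
$$
\end{Trm}

Lower estimates for $\sigma_n(T)$ only require the distribution of single
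linear functionals on $T$. We illustrate this for hyperbolic Haar sums. Let
$d\ge2$, $m\ge5$, and let
${\cal S}\subset\{s\in\mathbb Z_+^d:\ s_1+\dots+s_d=m\}$ have $L\ge1$
elements. There are $n=L2^m$ dyadic rectangles $R\subset[0,1)^d$ with sides
$2^{-s_1},\dots,2^{-s_d}$, $s\in{\cal S}$. Let $h_R$ be their Haar
functions, with values $0,\pm1$. Put $t(z)=(h_R(z))_R\in\R^n$ and
$T=\{t(z):\ z\in[0,1)^d\}$.

\begin{Trm}\label{th4}
Let $h\ge1$. Suppose that each cube of side $\ell\ge1$ contains at most
$c_*L\ell/h$ points of ${\cal S}$. Suppose also that ${\cal S}$ is covered
by cubes of sides $\ell_i\ge1$ with $\sum\ell_i\le c_*h$. Then
$$
m^{-\eps}\sqrt{Lh}\underset{\eps,d,c_*}{\lesssim}
r_{\lfloor n/28\rfloor}(T)\underset{d,c_*}{\lesssim}\sqrt{Lh}.
$$
\end{Trm}

Thus the answer is governed by the one-dimensional Hausdorff content of the
set of shapes. For the set of all shapes we have $h=m$, and we recover, up
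to $m^\eps$, the threshold found in \cite{tal94,bnu}. For a discrete
$\theta$-dimensional regular set of shapes of diameter $\asymp m$ we have
$h=m^{\min\{\theta,1\}}$.

\begin{Rem}
We do not know whether $(\ln N)^\eps$ in \eqref{main} can be replaced by a
constant. Accordingly, our results give exponents of logarithms and not
estimates up to constant factors.
\end{Rem}

Theorem~\ref{th1} resembles the theorem of Park and Pham \cite{park} and
the container lemma of Campos and Samotij \cite{cs}. In those results a
system of coordinates is given in advance, while here there is none. The
second moment computation in Lemma~\ref{cons} is modelled on the one for
spread measures \cite{alwz,fknp}.

\section{Preliminaries}

\begin{trma}\label{tA} {\rm (Talagrand \cite{tal87}).}
$\sigma_1(T)\asymp\E\|G\|_T$.
\end{trma}

\begin{trma}\label{tB} {\rm (see \cite{sidak,lif}).}
For centered jointly Gaussian $g_j$ we have
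$\Prob(|g_j|\le a_j\ \forall j)\ge\prod_j\Prob(|g_j|\le a_j)$
(\v Sid\'ak). A shift does not increase the Gaussian measure of a symmetric
convex set (Anderson). In particular, $\varphi_{AT}\le\varphi_T$ if
$\|A\|\le1$.
\end{trma}

Since $\sum_j(e+j/n)^{-8}\le ne^{-7}$, for an $n$-short sequence we get
\begin{equation}\label{sid}
\Prob\bigl(\sup\nolimits_j|\la G,u_j\ra|\le4\bigr)\ge e^{-n/100}.
\end{equation}

\begin{trma}\label{tC} {\rm (Sudakov, Dudley; see \cite{pisier}).}
If $0\in T$, then
$$
\sup_\eta\eta\sqrt{\ln{\cal N}(T,\eta)}\lesssim\E\|G\|_T
\lesssim\int_0^\infty\sqrt{\ln{\cal N}(T,\eta)}\,d\eta .
$$
\end{trma}

\begin{trma}\label{tD} {\rm (Talagrand \cite{tal96}).}
If $\dim H<\infty$ and $\Prob(G\in K)\ge e^{-n}$, then
$\E\dist^2(G,K)\le2n$.
\end{trma}

\begin{trma}\label{tE} {\rm (see \cite{kl,ll}).}
Suppose that $T$ is precompact and $\la G,t\ra$ has uniformly continuous
paths on $T$. For $a>0$, $b\in\R$, the estimates
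$e_n(S_T)\lesssim n^{-a-1/2}\ln^bn$ and $r_n(T)\lesssim n^{-a}\ln^bn$ are
equivalent. Moreover, with $\delta=r/\sqrt{2\varphi_T(r)}$,
$$
\ln{\cal N}(S_TB_H,2\delta)\le2\varphi_T(r),\qquad
\ln{\cal N}(S_TB_H,\delta)\ge\varphi_T(2r)-\ln2 .
$$
\end{trma}

\begin{trma}\label{tF} {\rm (Pisier \cite[Ch.~7]{pisier}).}
Every symmetric convex body in $\R^n$ has a linear image $K$ with
$\vol K=\vol(\sqrt nB_2^n)$ such that, for each $s\ge1$, the ball
$\sqrt nB_2^n$ is covered by at most $e^{Cn/s}$ shifts of $sK$.
\end{trma}

We denote mutual information by $I(\cdot\,;\cdot)$. We use its monotonicity
along Markov chains and the entropy inequality
\begin{equation}\label{dv}
\E(LY)\le\E(L\ln L)+\ln\E e^{Y},\qquad L\ge0,\quad \E L=1 .
\end{equation}

Let ${\bf A}$ be a finite probability space with positive masses. The
letters $\alpha,\beta,\dots$ denote its elements; under an expectation they
are independent unless a joint law is specified. A \emph{configuration} is
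a finite multiset in ${\bf A}$, and its points are treated as distinct even
if they have equal values. Let $X_m$ be the Poisson configuration of
intensity $m\Prob$. We use the following facts (see \cite{lp}). First,
\begin{equation}\label{mecke}
\E\sum_{\alpha\in X_m}h(\alpha,X_m)=m\,\E h(\alpha,X_m+\alpha).
\end{equation}
Second, a centered square integrable function $\Phi(X_m)$ has an orthogonal
chaos expansion. Its first kernel is $y(\alpha)=\E\Phi(X_m+\alpha)$, and
its first component has squared norm $m\|y\|^2$. Here and below
$\|\cdot\|$ denotes the $L_2$-norm of a vector-valued function.

For a function $f\ge0$ on nonempty configurations we put
$$
f[X]=\sum_{\varnothing\ne U\subset X}f(U),\qquad
\la f\ra_m=\E f[X_m]=\sum_{d\ge1}\frac{m^d}{d!}\,
\E f(\{\alpha_1,\dots,\alpha_d\}).
$$
A \emph{kernel} is a function $V\ge0$ on ${\bf A}^2$. It acts by
$(Vy)(\alpha)=\E_\beta V(\alpha,\beta)y(\beta)$. Products and the transpose
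$V^*$ refer to this action. The \emph{mass} of $V$ is $\E V$.

\section{Estimates for predictions of sums of independent vectors}

Let $\dim H<\infty$, and let ${\bf A}$ carry a measure preserving
involution $\alpha\mapsto-\alpha$. Let $x:{\bf A}\to H$ be odd. We set
$\xi(X)=\sum_{\alpha\in X}x(\alpha)$.

\begin{Sup}\label{sup}
We have $|x|\le k$, and for all unit vectors $u$ and all $s\ge1$
\begin{equation}\label{spread}
\E\la x,u\ra^2\le M^{-1},\qquad
\Prob(|\la x,u\ra|>\sqrt s)\le M^{-1}e^{-s}.
\end{equation}
\end{Sup}

An \emph{observation} of $X_m$ is a discrete random variable $\omega$
defined jointly with $X_m$. We put
$$
\kappa(\omega)=m^{-1}\E\bigl|\E(\xi(X_m)\,|\,\omega)\bigr|^2\le k^2,\qquad
J(\omega)=1+m^{-1}I(X_m;\omega).
$$

\begin{Trm}\label{th5}
Let $0<\eps<1$ and $k\ge k_0(\eps)$. Suppose that Assumption~\ref{sup}
holds and $1\le m\le M\exp(-\frac12\ln^3k)$. Then
$\kappa(\omega)\le k^\eps J(\omega)$ for every observation $\omega$ of
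$X_m$.
\end{Trm}

The proof occupies the rest of this section. If the assertion fails, two
configurations with the same observation have correlated sums. This
correlation is carried by a graph of mean degree $\lesssim J$. The same
bound applies to the graphs formed by paths of any fixed length. On the
other hand, by \eqref{spread}, each doubling of the length multiplies the
required degree by a power of $k$.

Put
$$
\gamma=\eps/3,\quad i_0=\lceil10/\gamma\rceil,\quad D=16k^4,\quad
B=D^{4^{i_0+1}},\quad Q=B^9 .
$$
In this section all constants depend only on $\gamma$, and $k$ is large. A
quantity is \emph{negligible} if it is $O(k^{-c})$ for every $c$.

\medskip
{\bf Choice of an extremal observation.} Let $\Psi(m)\le k^4$ be the
supremum of $\kappa^{1+\gamma}/J$ over observations of $X_m$. Suppose that
the theorem fails for $m_0$. Then $\Psi(m_0)>k^{3\gamma}$. Let $m$ be the
first of the numbers $m_0Q^i$, $i\ge0$, such that $\Psi(Qm)\le2\Psi(m)$.
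Here $i\le4\log_2k$, so $m/M$ is negligible. Also $\Psi(m)>k^{3\gamma}$.

Put $m_*=Qm$ and $X_*=X_{m_*}$. Fix an observation $\omega$ of $X_m$ whose
parameters satisfy $\kappa^{1+\gamma}/J\ge\Psi(m)/2$. Then
\begin{equation}\label{kj}
\kappa/J\ge k^\gamma/2,\qquad 1\le J\le k^2 ,
\end{equation}
and every observation $\omega'$ of $X_*$ satisfies
\begin{equation}\label{extr}
(\kappa(\omega')/\kappa)^{1+\gamma}\le4J(\omega')/J .
\end{equation}
We may apply $\omega$ to $\pm X_m$ with a random sign and include this sign
in $\omega$. This does not change $\kappa$ or $J$, and it makes the
constructions below symmetric under $X\mapsto-X$.

\begin{Lem}\label{ampl}
Let $z$ be a discrete random variable. For each of its values, let
$b(z)\in H$, and let $L_z$ be a probability density with respect to the law
of $X_*$. Put $\Phi=\E_z\,b(z)(L_z-1)$. Suppose that for some $\nu>0$ and
$\theta\gtrsim1$
$$
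\E_z\E (L_z\ln L_z)\le\nu J,\qquad \|b\|^2\le\nu\theta\kappa,\qquad
\E\la\Phi,\xi(X_*)\ra\ge\nu\theta\kappa/2 .
$$
Then $m_*\|\Phi\|^2\gtrsim\nu^2\kappa$.
\end{Lem}

\begin{proof}
Suppose that $m_*\|\Phi\|^2\le\nu^2\theta\kappa/R$ for some $R\ge1$, and
put $r=m_*R/\nu$. Given $X_*$, let $\omega'$ be a Poisson configuration of
values of $z$ with intensity $rL_z(X_*)\Prob(z)$. We compare it with the
Poisson law of intensity $r\Prob(z)$ and get
$$
I(X_*;\omega')\le r\,\E_z\E(L_z\ln L_z-L_z+1)\le m_*RJ .
$$
Hence $J(\omega')\le2RJ$. The vector
$\Theta=\sum_{z\in\omega'}b(z)-r\E b$ satisfies $\E(\Theta|X_*)=r\Phi$.
Therefore
$$
\E\la\Theta,\xi(X_*)\ra\ge m_*R\theta\kappa/2,\qquad
\E|\Theta|^2=r\|b\|^2+r^2\|\Phi\|^2\le2m_*R\theta\kappa .
$$
By the Cauchy--Schwarz inequality, $\kappa(\omega')\ge R\theta\kappa/8$.
Now \eqref{extr} gives $(R\theta/8)^{1+\gamma}\le8R$. So $R\lesssim1$.
\end{proof}

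{\bf Definition of the function $g$.} Let $X=X_m$, and let $X'$ be its
conditionally independent copy given $\omega$. The pair $(X,X')$ is
exchangeable, and $I(X;X')\le m(J-1)$. Put $b=\E(\xi(X)|\omega)$ and
$$
\Phi_0(X)=\E(b|X)=\E(\xi(X')|X),\qquad y_0(\alpha)=\E\Phi_0(X+\alpha).
$$
The function $y_0$ is odd, $\E\la y_0,x\ra=\kappa$, and
$m\|y_0\|^2\le\|\Phi_0\|^2\le m\kappa$. For unit $u$ we also have
$m\E\la y_0,u\ra^2\le\E\la\Phi_0,u\ra^2\le\E\la\xi(X),u\ra^2\le m/M$.
Let ${\bf A}_0=\{|y_0|\le2k\}$ and $g=y_0\chi_{{\bf A}_0}$. We claim that
\begin{equation}\label{g}
|g|\le2k,\qquad \E\la g,u\ra^2\le M^{-1},\qquad \|g\|^2\gtrsim\kappa .
\end{equation}

Only the last estimate needs proof. We have
$\E\la g,x\ra\ge\kappa-k\|y_0\|^2/(2k)\ge\kappa/2$. Construct $X$ from
$X_*$ as follows: keep each point of $X_*$ in ${\bf A}_0$ with probability
$1/Q$, and sample $X$ outside ${\bf A}_0$ independently. Conditional
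expectation given $X_*$ multiplies the $d$th chaos kernel by
$Q^{-d}\chi_{{\bf A}_0^d}$, as one checks on the functions
$\prod_{\alpha\in X}(1+h(\alpha))$. So it multiplies the squared norm of
the $d$th component by at most $Q^{-d}$. For $\Phi=\E(\Phi_0|X_*)$ this
gives
$$
\E\la\Phi,\xi(X_*)\ra=m\E\la g,x\ra\ge m\kappa/2,\qquad
m_*\|\Phi\|^2\le m^2(\|g\|^2+\kappa/Q).
$$
Apply Lemma~\ref{ampl} with $z=\omega$, $\nu=m$, $\theta=1$, and with $L_z$
the conditional density of $X_*$ given $\omega=z$. This proves \eqref{g}.

\medskip
{\bf Definition of the kernel $W$.} Call a point $\alpha$ of a
configuration \emph{isolated} if $|\la x(\alpha),x(\beta)\ra|$ and
$|\la g(\alpha),g(\beta)\ra|$ are at most $(8k^2)^{-1}$ for all its other
points $\beta$. By \eqref{spread} and \eqref{g}, a given $\alpha$ fails to
be isolated in $X+\alpha$ with negligible probability. Join an isolated
$\alpha\in X$ to an isolated $\beta\in X'$ if
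$$
\max\{|\la g(\alpha),x(\beta)\ra|,\ |\la x(\alpha),g(\beta)\ra|\}\ge1 .
$$
Suppose that $d$ isolated points $\beta$ satisfy
$|\la g(\alpha),x(\beta)\ra|\ge1$. Summing the $x(\beta)$ with suitable
signs, we get $d^2\le4k^2(dk^2+d^2/(8k^2))$, so $d\le8k^4$. The other
inner product is treated in the same way. Thus all degrees are at most $D$.

Define the symmetric kernel $W$ by
$\E\sum_{\rm edges}h(\alpha,\beta)=m\,\E(Wh)$. Let $V_0$ be its restriction
to the set $\{|\la g(\alpha),x(\beta)\ra|\ge1\}$.

For $\alpha\in{\bf A}$, take $X_m+\alpha$ as the first configuration and
sample $X'$ from its conditional law. Let $S(\alpha)\subset X'$ be the set
of neighbours of the added point. By \eqref{mecke}, $S(\alpha)$ has
intensity $W(\alpha,\cdot)\Prob$. Let $\varrho(\alpha,\cdot)$ be the
density of this $X'$ with respect to the law of $X_m$. By \eqref{mecke}
again, the conditional intensity of $X$ given $X'$ is
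$m\varrho(\cdot,X')\Prob$. We apply \eqref{dv} to
$\sum_{\alpha\in X}\ln\varrho(\alpha,X')$, conditionally on $X'$, and get
$I(X;X')\ge m\E(\varrho\ln\varrho-\varrho+1)$. Hence
\begin{equation}\label{rho}
\E(\varrho\ln\varrho)\le J-1 .
\end{equation}

\begin{Lem}\label{start}
$\E\la g,V_0x\ra\ge\|g\|^2-J-1$.
\end{Lem}

\begin{proof}
We have $\E\la\sum_{\alpha\in X}g(\alpha),\xi(X')\ra=m\|g\|^2$. Independent
sign changes of the points preserve both the Poisson law and isolation. So
the sums of $g$ and of $x$ over non-isolated points have second moments
that are negligible multiples of $m$. Omitting these points therefore
changes the expectation by at most $m$.

It remains to omit the pairs for which $a=\la g(\alpha),x(\beta)\ra$
satisfies $|a|<1$. Fix $\alpha$, and let $Y$ be the sum of these $a$ over
isolated $\beta\in X'$. Under the Poisson law of $X'$, the sign changes and
the bound $\cosh a-1\le a^2$ give $\E e^{\pm Y}\le\exp(4k^2m/M)$. So
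$\E e^{|Y|}\le e$. By \eqref{dv} and \eqref{rho}, $\E(\varrho|Y|)\le J$.
\end{proof}

Call a kernel \emph{admissible} if $V\le W^t$ for some $1\le t\le2^{i_0}$.
In this case $V^*$ is admissible too.

\begin{Lem}\label{tree}
For an admissible $V$ there is a random pair $(\alpha,S)$ with the
following properties. The point $\alpha$ has law $\Prob$, $\card S\le B$,
and the intensity of $S$ given $\alpha$ is $V(\alpha,\cdot)\Prob$. For all
$f,f_\alpha\ge0$,
\begin{gather}
\E f[S]\le Bm^{-1}\la f\ra_{Bm},\label{gen}\\
\E\ln(1+f_\alpha[S])\le J\quad\text{if }\la f_\alpha\ra_{Bm}\le1
\text{ for all }\alpha .\label{cheap}
\end{gather}
\end{Lem}

\begin{proof}
Consider the branching process started from $\alpha$ in which the children
of a point $\beta$ form an independent copy of $S(\beta)$. Its generation
$S_t$ has at most $D^t$ points and intensity $W^t(\alpha,\cdot)\Prob$. Put
$m_1=m$ and $m_{t+1}=D^{t+2}m_t$. We show by induction that
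\begin{equation}\label{ind}
\E f[S_t]\le Dm^{-1}\la f\ra_{m_t},\qquad
\E\ln(1+f_\alpha[S_t])\le J\ \text{ if all }\la f_\alpha\ra_{m_t}\le1 .
\end{equation}

Let $t=1$. A nonempty subset of $X'$ lies in at most $D$ neighbourhoods, so
$m\E f[S_1]\le D\,\E f[X']$. The second estimate follows from
$S_1\subset X'$, \eqref{dv} and \eqref{rho}.

For the induction step we may assume that $f$ vanishes on configurations
with more than $D^{t+1}$ points. Put
$$
f'(\{\beta_1,\dots,\beta_p\})=\E\sum f(U_1+\dots+U_p),
$$
where the sum is over nonempty $U_i\subset S(\beta_i)$ and the sets
$S(\beta_i)$ are independent. Then
$\E(f[S_{t+1}]\,|\,\alpha,S_t)=f'[S_t]$. We apply the case $t=1$ to each
$\beta_i$ and obtain
$$
\la f'\ra_{m_t}\le\sum_{p\ge1}\frac{m_t^p}{p!}\sum_{d_1,\dots,d_p\ge1}\
\prod_{i=1}^p\frac{Dm^{d_i-1}}{d_i!}\;\E f(\{\alpha_1,\dots,\alpha_d\}),
\qquad d=\sum d_i .
$$
A set of $d$ elements has at most $d^d$ partitions. So the total
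coefficient for a given $d\le D^{t+1}$ is at most
$(dDm_t)^d/d!\le m_{t+1}^d/d!$. Thus
$\la f'\ra_{m_t}\le\la f\ra_{m_{t+1}}$. Together with Jensen's inequality
this gives \eqref{ind} for $t+1$.

For $t\le2^{i_0}$ we have $D^t\le B$ and $m_t\le Bm$. To obtain $S$, keep
each $\beta\in S_t$ with probability $V(\alpha,\beta)/W^t(\alpha,\beta)$.
\end{proof}

\begin{Lem}\label{cons}
Let $V$ be admissible.
\begin{enumerate}
\item $\E\,V\ln(1+V/m_*)\le J$.
\item If $\|Vx\|^2\gtrsim\kappa$, then $\|V^*Vx\|^2\gtrsim\kappa$.
\item Let $P_\alpha$ be the spectral projection of the operator
$\E_\beta V(\alpha,\beta)\,x(\beta)\otimes x(\beta)$ for the eigenvalues
$\ge B^{-12}$. Then for every $y:{\bf A}\to H$ with $|y|\le B^3$
$$
\E\,V(\alpha,\beta)|P_\alpha y(\beta)|^2\le\|y\|^2+1 .
$$
\end{enumerate}
\end{Lem}

\begin{proof}
1. Use \eqref{cheap} with
$f_\alpha(U)=\prod_{\beta\in U}(V(\alpha,\beta)/m_*)$. Here
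$\la f_\alpha\ra_{Bm}\le e^{B^2/Q}-1\le1$.

2. Let $(\alpha,S)$ be as in Lemma~\ref{tree}. Let $L_\alpha$ be the
density of $S+X_*$ given $\alpha$, where $X_*$ is independent of
$(\alpha,S)$. Write $X_\beta$ for the multiplicity of $\beta$ in $X$. Put
$\mu_\beta=m_*\Prob(\beta)$ and $(a)_j=a(a-1)\cdots(a-j+1)$. The first
formula below gives $L_\alpha$, and the second defines $f_\alpha$:
$$
L_\alpha(X)=\E\Bigl(\prod_\beta (X_\beta)_{S_\beta}\mu_\beta^{-S_\beta}
\Bigm|\alpha\Bigr),\qquad
f_\alpha(U)=\E\Bigl(\prod_\beta (S_\beta)_{U_\beta}\mu_\beta^{-U_\beta}
\Bigm|\alpha\Bigr).
$$
For every function $h$ and every fixed configuration $Y$ we have
\begin{equation}\label{corr}
\la hf_\alpha\ra_{m_*}=\E(h[S]\,|\,\alpha),\qquad
\E L_\alpha(Y+X_*)=1+f_\alpha[Y].
\end{equation}
The first identity is immediate, and the second follows from Vandermonde's
identity. In particular,
$\la f_\alpha\ra_{Bm}\le(1+B/Q)^B-1\le1$. By Jensen's inequality and
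\eqref{cheap},
$$
\E(L_\alpha\ln L_\alpha)=\E\ln L_\alpha(S+X_*)
\le\E\ln(1+f_\alpha[S])\le J .
$$

Put $b=Vx$, so that $|b|\le B^2$, and let
$\Phi=\E_\alpha b(\alpha)(L_\alpha-1)$. Then
$\E\la\Phi,\xi(X_*)\ra=\|b\|^2$. By \eqref{corr},
$\E L_\alpha L_{\alpha'}=1+\la f_\alpha f_{\alpha'}\ra_{m_*}$ for fixed
$\alpha,\alpha'$. Hence
$$
\|\Phi\|^2=\bigl\la\,|\E_\alpha b(\alpha)f_\alpha|^2\bigr\ra_{m_*}.
$$
One-point configurations contribute $\|V^*b\|^2/m_*$. If $\card U=d$, then
\eqref{gen} and \eqref{corr} give
$\E_\alpha f_\alpha(U)\le Bm^{-1}(B/Q)^d$. So the other configurations
contribute at most
$$
B^4\cdot\frac Bm\;\E\sum_{d\ge2}\binom{\card S}{d}\Bigl(\frac BQ\Bigr)^d
\le\frac{B^9}{mQ^2}=\frac1{m_*}.
$$
Lemma~\ref{ampl} with $\nu=1$ and $\theta=\|b\|^2/\kappa$ gives
$\|V^*b\|^2+1\gtrsim\kappa$. It remains to use \eqref{kj}.

3. Let $(\beta,S)$ be the pair from Lemma~\ref{tree} for $V^*$. The
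left-hand side equals $\E\sum_{\alpha\in S}|P_\alpha y(\beta)|^2$. The
operator $\sum_{\alpha\in S}P_\alpha$ has the same norm as the block matrix
$(P_\alpha P_{\alpha'})$. This norm is at most $1+B\sqrt Z$, where $Z$ is
the sum of $\tr P_\alpha P_{\alpha'}$ over ordered pairs of distinct points
of $S$. Since $\E P_\alpha\le B^{13}\,\E\, x\otimes x$, from \eqref{gen}
and \eqref{spread} we get
$$
\E Z\le B^3m\tr(\E P_\alpha)^2\le B^{29}k^2m/M .
$$
This is negligible, and the assertion follows.
\end{proof}

Call a kernel $V$ \emph{$j$-stable} if $\|V'x\|^2\gtrsim\kappa$ for all
kernels $V'\le V$ with $\E(V-V')\le j$. The constant here gets worse in the
next lemma. This is harmless, because the lemma is used only $i_0$ times.

\begin{Lem}\label{double}
Let $V\le W^t$ be admissible and $j$-stable. Then $j\le2J$, and there is a
$\tilde j$-stable kernel $\tilde V\le W^{2t}$ with
$\tilde j\gtrsim k^{\gamma/2}j$.
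\end{Lem}

\begin{proof}
{\bf Step 1.} By assertion 1 of Lemma~\ref{cons}, the part of $V$ on
$\{V>m_*\}$ has mass at most $2J$. By \eqref{spread}, the remaining part
$V'$ satisfies $|V'x|^2\le Bm_*/M$, which is negligible. So $j\le2J$.

Put $\ell=2J/j\ge1$, and let $V_1$ be the restriction of $V$ to
$\{V\le m_*e^\ell\}$. By the same assertion, $\E(V-V_1)\le j/2$.

{\bf Step 2.} Let $P_\alpha$ be the projections defined by $V$ in
Lemma~\ref{cons}. Take a continuous function $\psi:[0,\infty)\to[0,1]$
equal to $1$ on $[0,2]$ and to $0$ on $[4,\infty)$. For $|y|\le B^3$ put
$$
V_y(\alpha,\beta)=V_1(\alpha,\beta)\,
\psi\Bigl(\frac{j\,|P_\alpha y(\beta)|^2}{\|y\|^2+1}\Bigr).
$$
By assertion 3 of Lemma~\ref{cons}, $\E(V_1-V_y)\le j/2$. The continuous
map $y\mapsto V_y^*V_yx$ takes the compact convex set
$\{y:\ \max|y|\le B^3\}$ into itself. By Brouwer's theorem it has a fixed
point $y$. Stability gives $\|V_yx\|^2\gtrsim\kappa$. Hence
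$\|y\|^2\gtrsim\kappa$ by assertion 2 of Lemma~\ref{cons}. Put
$\tilde V=V_y^*V_y\le W^{2t}$. Then $\tilde Vx=y$.

{\bf Step 3.} Consider the measure on triples $(\beta',\alpha,\beta)$ with
density $V_y(\alpha,\beta')V_y(\alpha,\beta)$. Its marginal in
$(\beta',\beta)$ has density $\tilde V$. Write
$$
\la y(\beta'),x(\beta)\ra=\la P_\alpha y(\beta'),x(\beta)\ra
+\la y(\beta')-P_\alpha y(\beta'),x(\beta)\ra .
$$
By the definition of $P_\alpha$, the square of the second term has integral
at most $B\cdot B^6\cdot B^{-12}$. So this term exceeds $1$ in absolute
value on a set of measure at most $B^{-5}$.

For the first term, fix $(\beta',\alpha)$ and use \eqref{spread} with
$s=\ell$. This term exceeds $\sqrt\ell\,|P_\alpha y(\beta')|$ in absolute
value on a set of measure at most $B\cdot m_*e^\ell\cdot M^{-1}e^{-\ell}$,
which is negligible. On the support of the measure we have
$|P_\alpha y(\beta')|^2\le8\|y\|^2/j$.

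Thus, outside a set of measure at most $2B^{-5}$,
$$
|\la y(\beta'),x(\beta)\ra|\le1+4\|y\|\sqrt J/j\le5\|y\|\sqrt J/j=:\zeta .
$$
Here we used $j\le2J$ and \eqref{kj}. On the exceptional set the inner
product is at most $B^4$ in absolute value.

Let $\tilde j=\|y\|^2/(4\zeta)$. If $V'\le\tilde V$ and
$\E(\tilde V-V')\le\tilde j$, then
$$
\E\la y,V'x\ra\ge\|y\|^2-\zeta\tilde j-1\ge\|y\|^2/2 .
$$
So $\|V'x\|^2\ge\|y\|^2/4\gtrsim\kappa$. Finally,
$\tilde j=j\|y\|/(20\sqrt J)\gtrsim k^{\gamma/2}j$ by \eqref{kj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th5}]
We have $|\la g(\alpha),x(\beta)\ra|\le2k^2$. Hence Lemma~\ref{start},
\eqref{g} and \eqref{kj} show that $V_0\le W$ is $k^{-2}$-stable. After
$i_0$ applications of Lemma~\ref{double} we get an admissible $j$-stable
kernel with $j\gtrsim k^3$. But $j\le2J\le2k^2$, a contradiction.
\end{proof}

\section{Proof of the inverse theorem}

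\begin{proof}[Proof of assertion 1 of Theorem~\ref{th1}]
We may assume that $\eps\le1/2$, $\dim H<\infty$ and $\varphi_T(1)\le n$.
Let $k=\max\{\lceil\ln N\rceil,k_1\}$, where $k_1=k_1(\eps)$ is a large
integer. Put
$$
\Lambda=k^\eps,\qquad R=\exp(\ln^3k),\qquad q=\lceil\log_2R\rceil .
$$
We construct the inclusion \eqref{incl} with $\dim F\le13n$, with an
$n$-short sequence, and with $\lambda\lesssim\Lambda$. Each time we add a
subspace to $F$ in Steps 1 and 2, we replace $T$ by its projection onto the
orthogonal complement. By Theorem~\ref{tB} this preserves the hypothesis.

{\bf Step 1.} Choose $t_1,\dots,t_d\in T$, for as long as possible, so that
each lies at distance greater than $1$ from the span of the preceding ones.
Successive conditioning gives $\Prob(\|G\|_T\le1)\le0.7^d$, so $d\le3n$. We
add their span to $F$. Now $T\subset B_H$.

{\bf Step 2.} Let $K=\aco T\cap Rn^{-1/2}B_H$. We show that there is a
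subspace $E$ such that
\begin{equation}\label{width}
\dim E\le9n,\qquad \E\|G\|_{P_{E^\perp}K}\le9q .
\end{equation}
The argument adapts the standard proof of Pisier's estimate for the
$K$-convexity constant (see \cite{pisier}).

Minimize $\E\|G\|_{AK}-qn^{-1}\ln|\det A|$ over $\|A\|\le1$. We may take
the minimizer $A$ positive definite. Put $w=\E\|G\|_{AK}$, and let
$Z(G)\in AK$ be the gradient of $\|\cdot\|_{AK}$ at $G$. The matrix
$\Gamma=\E\,Z\otimes G$ is the Hessian at zero of the convex function
$\E\|G+\cdot\|_{AK}$. So $\Gamma\ge0$, and $\tr\Gamma=w$.

For a unit vector $v$, replace $A$ by $(I+s\,v\otimes v)A$ and
differentiate at $s=0$. Small negative $s$ are always allowed, so
$\la\Gamma v,v\ra\le q/n$. If $v$ is an eigenvector of $A$ with eigenvalue
less than $1$, then small positive $s$ are allowed too, and equality holds.
Let $E$ be the span of these eigenvectors. Then
$$
\dim E\le nw/q,\qquad \tr\Gamma^2\le qw/n,\qquad
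\E\|G\|_{P_{E^\perp}K}\le w .
$$

By Bernstein's inequality and the Hahn--Banach theorem, there is a signed
measure $\mu$ on $[-\frac12,\frac12]$ of variation at most $2q$ such that
$\int p\,d\mu=p'(0)$ for all polynomials of degree at most $q$. For $d>q$
we have $|\int\rho^d\,d\mu|\le q/R$. Put
$$
\tilde Z(G)=\int\E_{G'}Z\bigl(\rho G+\sqrt{1-\rho^2}\,G'\bigr)\,d\mu(\rho)
\in2q\,AK ,
$$
where $G'$ is an independent copy of $G$. The Hermite expansion gives
$\E\la\tilde Z,G\ra=w$ and $\|\tilde Z\|\le\sqrt{qw/n}+q/\sqrt n$. The
polar of $AK$ has Gaussian measure at least $e^{-n}$. Comparing $G$ with
its nearest point in this polar and using Theorem~\ref{tD}, we get
$$
w\le2q+\sqrt{2n}\,\|\tilde Z\|\le2q+\sqrt{2qw}+\sqrt2\,q .
$$
Hence $w\le9q$, and \eqref{width} follows.

If $n\le R^2$, then $K=\aco T$, and Theorem~\ref{tA} finishes the proof. So
let $n>R^2$, and put $m=n/R>R$.

By random sampling (Maurey's argument), each point of $\aco T$ lies within
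$Rn^{-1/2}$ of an average of $\lceil n/R^2\rceil$ points of $\pm T$. So
$\aco T$ is covered by at most $e^m$ shifts of $2K$. We add $E$ to $F$. By
\eqref{width} and Theorem~\ref{tC}, the new set $T$ satisfies
\begin{equation}\label{ent}
\ln{\cal N}(\aco T,\eta)\le m+Cq^2\eta^{-2},\qquad \eta>0 .
\end{equation}

{\bf Step 3.} Put $M_0=\lfloor n/(16k^4)\rfloor$. We enlarge a set
${\cal H}=F'+\Lambda\aco{\cal D}$ in rounds, starting from
${\cal H}=\{0\}$. Here $F'$ is a subspace and ${\cal D}\subset B_H$ is
finite.

Let $T_0=\{t\in T:\ \dist(t,{\cal H})>k^{-1/2}\}$. If $T_0$ is empty, we
stop. Otherwise, for $t\in T_0$ let $\pi t$ be the nearest point of
${\cal H}$, and put $\rho=t-\pi t$. Then $\rho\perp F'$ and
$\la\rho,t\ra\ge|\rho|^2>1/k$. We set
$$
x_t=\Lambda\rho/\la\rho,t\ra,\qquad\text{so that}\qquad
|x_t|\le k,\quad \la x_t,t\ra=\Lambda .
$$

A round consists of two parts. First, let $E'$ be spanned by the $M_0$
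leading eigenvectors of $\sum_{t\in T_0}x_t\otimes x_t$ (or $E'=H$ if
$\dim H<M_0$). Add $E'$ to $F'$, and mark all $t$ with $|P_{E'}x_t|>1$.
Second, suppose that for some $s\in\N$ and some unit $u$, more than
$e^{-s}M_0^{-1}\card T_0$ unmarked points satisfy $|\la x_t,u\ra|>\sqrt s$.
Then mark these points and add $u/\sqrt s$ to ${\cal D}$. Repeat this while
it is possible. For each $s$, at most $M_0e^s$ vectors are added.

We claim that for a marked $t$ the squared distance to ${\cal H}$ decreases
by at least $1/(4k^3)$. In the first part this follows from
$|P_{E'}\rho|>k^{-3/2}$. In the second part, choose the sign of $u$ so that
$\la x_t,u\ra>\sqrt s$. Let $v$ be the component of
$\Lambda u/\sqrt s-\pi t$ orthogonal to the old $F'$. Then
$\la\rho,v\ra>|\rho|^2>1/k$ and $|v|\le2\sqrt k$. The point
$\pi t+v/(4k^2)$ lies in the new ${\cal H}$ and gives the claim.

In Step 4 we show that every round marks at least half of $T_0$. Given
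this, each round multiplies $\sum_{t\in T_0}\dist^2(t,{\cal H})$ by at most
$1-1/(8k^3)$. Initially this sum is at most $e^k$. So the process stops
after at most $16k^4$ rounds.

At the end $\dim F'\le n$, and for each $s$ the set ${\cal D}$ has at most
$ne^s$ vectors of norm $s^{-1/2}$. We call $s$ their level. Adjoin the at
most $e^k$ residuals $t-\pi t$ at level $k$, and order all the vectors by
level. If the $j$th vector has level $s$, then $j\le3ne^s$, so
$\ln(e+j/n)\le3s$. After division by $\sqrt3$ the sequence is $n$-short.
This gives \eqref{incl} with $\lambda=\sqrt3(\Lambda+1)$.

{\bf Step 4.} Suppose that after some round the set $T_1$ of unmarked
points contains more than half of $T_0$. Give
${\bf A}=T_1\times\{\pm1\}$ the uniform measure, and put
$x(t,\pm1)=\pm\frac13(x_t-P_{E'}x_t)$.

Assumption~\ref{sup} holds with $M=M_0/k^2$. Indeed, the first inequality
in \eqref{spread} follows from the choice of $E'$. For the second, note
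that $|\la x,u\ra|>\sqrt s$ implies
$|\la x_t,u\ra|>2\sqrt s\ge\sqrt{\lceil s\rceil}$. Since
$M/m\ge R/(32k^6)$, Theorem~\ref{th5} applies.

Let $\xi=\xi(X_m)$, and let $\tau$ be the sum of the vectors $\pm t$ over
the points $(t,\pm1)\in X_m$. Then
\begin{equation}\label{low}
\E\la\xi,\tau\ra\ge m(\Lambda-1)/3,\qquad \E|\xi|^2\le mk^2,\qquad
\E|\tau|^4\lesssim m^2 .
\end{equation}
Put $\tau'=\tau$ if $\card X_m\le2m$ and $|\tau|\le\sqrt m\ln k$, and
$\tau'=0$ otherwise. By Chebyshev's inequality and the subgaussian bound
for Rademacher sums in a Hilbert space,
$\Prob(\tau'\ne\tau)\le1/m+Ce^{-c\ln^2k}$. So
$|\E\la\xi,\tau-\tau'\ra|\le m$ by H\"older's inequality.

We have $\tau'\in2m\aco T$. Let $\eta_i=2^{-i}\sqrt m\ln k$ and $\tau_0=0$.
For $i\ge1$, let $\tau_i$ be the point nearest to $\tau'$ in a minimal
$\eta_i$-net of $2m\aco T$. By \eqref{ent}, the observation
$(\tau_{i-1},\tau_i)$ has $J\lesssim1+q^2m\eta_i^{-2}$. Since
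$|\tau_i-\tau_{i-1}|\le3\eta_i$, Theorem~\ref{th5} gives
$$
\E\la\xi,\tau_i-\tau_{i-1}\ra\le3\eta_i\sqrt{mk^\eps J}
\lesssim mk^{\eps/2}\ln^3k .
$$
After $O(\ln k)$ steps we have $\eta_i\le\sqrt m/k$, and then
$\E\la\xi,\tau'-\tau_i\ra\le m$. Hence
$\E\la\xi,\tau\ra\lesssim mk^{\eps/2}\ln^4k$. For large $k$ this
contradicts \eqref{low}.
\end{proof}

\begin{proof}[Proof of assertion 2 of Theorem~\ref{th1}]
For $0\le i\le l$, let $T\subset F_i+\lambda_i\aco\{u_{i,j}\}$, where
$\dim F_i<2^i$ and $(u_{i,j})_j$ is $2^i$-short. Put
$E_i=F_0+\dots+F_i$, $E_{l+1}=H$ and $H_i=E_{i+1}\ominus E_i$. Since
$F_0=\{0\}$, we have $H=H_0\oplus\dots\oplus H_l$. Moreover,
\begin{equation}\label{block}
\sup_{t\in T}|\la y,t\ra|\le\lambda_i\sup_j|\la y,P_{H_i}u_{i,j}\ra|,
\qquad y\in H_i .
\end{equation}
Let $G_i$ be the component of $G$ in $H_i$. By \eqref{sid},
$\Prob(\|G_i\|_T\le4\lambda_i)\ge e^{-2^i}$.

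In dimension $d$, shrinking a set by a factor $\delta\le1$ multiplies its
Gaussian measure by at least $\delta^d$. For $i<l$ we use this with
$d\le2^{i+1}$ and $\delta_i=\exp(-2^{(l-i)/2})$. The $G_i$ are independent,
and $\sum_i2^i2^{(l-i)/2}\lesssim2^l$. Hence
$\|G\|_T\le4\lambda_l+4\sum_{i<l}\delta_i\lambda_i$ with probability at
least $e^{-C2^l}$.
\end{proof}

\section{Estimates of entropy numbers, volumes and Haar sums}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $T'\subset T$ be an $\eta$-net with $\eta=r_n^2(T)$ and
$\card T'\le{\cal N}(T,\eta/2)$. Let $T''$ be the set of differences
between the points of $T$ and their nearest points in $T'$. By
\eqref{cover} and Theorems~\ref{tA} and \ref{tC},
$\sigma_1(T'')\lesssim\sqrt\eta$. Applying \eqref{main} to $T'$, we get
\begin{equation}\label{inf}
\sigma_{15n}(T)\underset{\eps,T}{\lesssim}
r_n(T)\ln^\eps\bigl(2+1/r_n(T)\bigr)\qquad\text{for every }\eps>0 .
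\end{equation}

Condition 3 means that $r_n=n^{-a}(\ln n)^{b+o(1)}$. By \eqref{inf},
\eqref{direct} and Theorem~\ref{tE}, the three upper estimates are
equivalent. It remains to transfer the lower estimates.

Under condition 1, the lower estimate of $r_n$ follows from \eqref{inf}.
Under condition 2, it follows from the first inequality of
Theorem~\ref{tE}, which gives $e_{Cn}(S_T)\lesssim r_n/\sqrt n$.

Now let condition 3 hold. The second inequality of Theorem~\ref{tE} gives
the lower estimate of $e_n(S_T)$. By the upper estimate of $\sigma_n$, the
terms of \eqref{direct} with $2^{l-i}>l^\eps$ have sum $o(r_{C2^l})$. So
$\sigma_{\lfloor2^ll^{-\eps}\rfloor}\gtrsim r_{C2^l}$ for large $l$. Since
$\eps$ is arbitrary, condition 1 follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
Let $n\ge2$. Put $K$ in the position of Theorem~\ref{tF}; then
$(\vol K)^{1/n}\asymp1$. Write $K=\{y:\ \sup_{t\in T}|\la y,t\ra|\le1\}$
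with $\card T\le N$. By Anderson's inequality,
$\Prob(G\in2sK)\ge\frac34e^{-Cn/s}$. So $r_j(T)\lesssim n/j$ for
$1\le j\le n$.

Choose $l$ with $2^{l+1}\le n<2^{l+2}$. By Theorems~\ref{th1} and \ref{tA},
we have \eqref{block} with $\lambda_i=C_\eps2^{l-i}\ln^\eps N$. The vectors
$P_{H_i}u_{i,j}$ together form an $n$-short sequence; let $U$ be the
corresponding set. Put $A=\sum_i2^{i-l-1}\lambda_i^{-1}P_{H_i}$. By
\eqref{block}, $A(U)\subset K$. Since $\dim H_i\le2^{i+2}$ and
$\sum_i2^i(l-i)\lesssim n$, the estimate for $\det A$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th4}]
Constants in this proof depend on $d$ and $c_*$.

{\it The upper estimate.} Split ${\cal S}$ into nonempty parts of sizes
$L_i$ that lie in cubes of sides $\ell_i$. The corresponding block of
$t(z)$ has norm $\sqrt{L_i}$ and takes at most $2^{m+2d\ell_i}$ values.
After division by $C\sqrt{L_i\ell_i}$, these values form a $2^m$-short
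sequence. There are at most $L$ parts, so the union of these sequences is
$n$-short. Thus \eqref{incl} holds with $F=\{0\}$ and
$\lambda=C\sum\sqrt{L_i\ell_i}\lesssim\sqrt{Lh}$. It remains to use
\eqref{sid}.

{\it The lower estimate.} Let $z$ be uniform in $[0,1)^d$; then
$\E\,t\otimes t=2^{-m}I$. Suppose that \eqref{incl} holds with
$\dim F\le n/2$ and an $n$-short sequence. We may assume that $u_j\perp F$.
Then
\begin{equation}\label{test}
L/2\le\E|P_{F^\perp}t|^2\le\lambda\,\E\sup_j|\la t,u_j\ra| .
\end{equation}

For two points $z,z'$, let $\nu_i$ be the number of common leading binary
digits of $z_i$ and $z_i'$. Put $p=(\nu_1+\dots+\nu_d-m)_+$. The shapes of
the rectangles that contain both points lie in a cube of side $p+1$. So
$|\la t(z),t(z')\ra|\lesssim(1+p)L/h$. For fixed $z$ and $j\ge1$, the set
$\{z':\ p=j\}$ has measure at most $(m+j+1)^{d-1}2^{-m-j}$. Hence
$\int(2^{p/2}-1)\,dz'\lesssim m^{d-1}2^{-m}$.

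Let $|u|=1$, $a>0$, and let $\mu>0$ be the measure of the set
$\{\la t,u\ra>a\}$. The mean of $t$ over this set has norm at least $a$. By
Jensen's inequality,
$$
a^2\lesssim\frac Lh\Bigl(1+\ln\bigl(1+Cm^{d-1}2^{-m}/\mu\bigr)\Bigr).
$$
So $\mu\lesssim m^{d-1}2^{-m}e^{-ca^2h/L}$ for $a^2\ge CL/h$. We sum this
over the vectors $\pm u_j$. For such $a$ we get
$$
\Prob\bigl(\sup\nolimits_j|\la t,u_j\ra|>a\bigr)
\lesssim m^{2d}e^{-ca^2h/L}.
$$
Now \eqref{test} gives $\lambda\gtrsim\sqrt{Lh/\ln m}$. Since
$\ln\card T\lesssim m$, the lower estimate follows from \eqref{main}.
\end{proof}

\end{document}
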